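\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\newcommand{\IF}{\mathbb F_q}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\calc}{\mathcal C}
\newcommand{\call}{\mathcal L}
\newcommand{\calo}{\mathcal O}
\DeclareMathOperator{\asmb}{asmb}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\tr}{tr}

\title[Colimits of hyperbolic groups]{Colimits of hyperbolic groups and the Baum-Connes Conjecture with trivial coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a colimit of hyperbolic groups which violates the Baum-Connes Conjecture with trivial coefficients. This answers a question discussed by Bartels, Echterhoff and L\"uck. The group is a lacunary hyperbolic graphical small cancellation quotient of a free group, and the obstruction is a spectral projection of irrational trace. We deduce that every non-elementary hyperbolic group has a quotient which is a colimit of hyperbolic groups and violates the conjecture.\\[2mm]
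keywords: Baum-Connes Conjecture, colimits, graphical small cancellation.\\[1mm]
AMS-classification: 19K56, 46L80, 20F06, 20F67.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{The assembly map}
For a discrete group $G$, the \emph{Baum-Connes Conjecture with trivial coefficients} \cite{BCH} asserts the bijectivity of
\begin{equation}\label{asmb}
\asmb^G_n\colon K_n^G(\underline{E}G)\to K_n(C^*_r(G)).
\end{equation}
It holds for hyperbolic groups \cite{Laf02,MY}, even with arbitrary coefficients \cite{Laf12}.

Denote by $\tr$ the standard trace of $C^*_r(G)$, extended to matrices by summing the diagonal entries. By a theorem of L\"uck \cite[Theorem~0.3]{Lueck},
\begin{equation}\label{rational}
\tr\bigl(\asmb_0^G(x)\bigr)\in\IQ\qquad\text{for all }x\in K_0^G(\underline{E}G).
\end{equation}

\subsection{Conventions}
Graphs have no loops and no multiple edges. A path is \emph{reduced} if it does not backtrack. An \emph{immersion} is a locally injective map of graphs. The \emph{girth} is the length of a shortest cycle. Structure maps of directed systems need not be injective.

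\subsection{Colimits of hyperbolic groups}
Bartels, Echterhoff and L\"uck \cite{BEL} proved the Bost Conjecture and the $K$-theoretic Farrell-Jones Conjecture for all colimits of hyperbolic groups. This class contains the groups of Gromov \cite{Gromov} for which Higson, Lafforgue and Skandalis \cite{HLS} disproved the Baum-Connes Conjecture \emph{with} coefficients. Whether a group of this kind can fail the conjecture with trivial coefficients was left open in \cite[Section~0.5]{BEL}. We show that it can.

\begin{theorem}[A counterexample with trivial coefficients]\label{main}
There are a finitely generated free group $\Phi$, a sequence of epimorphisms $\Phi\to G_1\to G_2\to\cdots$ with colimit $G$, and a self-adjoint matrix $T\in M_r(\IQ\Phi)$ with the following properties:
\begin{enumerate}[(i)]
\item Each $G_i$ is hyperbolic. The group $G$ is lacunary hyperbolic and is a graphical small cancellation quotient of $\Phi$ with finite relator graphs;
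\item The spectrum of $T$ in $M_r(C^*_r(G))$ is contained in
\[
\Sigma=\left[-\tfrac1{50},\tfrac1{50}\right]\cup\left[\tfrac{49}{50},\tfrac{51}{50}\right].
\]
The spectral projection $P$ belonging to the second interval has irrational trace;
\item No non-zero multiple of $[P]\in K_0(C^*_r(G))$ lies in the image of the assembly map~\eqref{asmb}.
\end{enumerate}
\end{theorem}

Theorem~\ref{main} will be derived in Section~\ref{sec:limit} from Proposition~\ref{gap}. Such examples can be found arbitrarily close to any non-elementary hyperbolic group.

\begin{theorem}[Quotients of hyperbolic groups]\label{quotients}
Let $H$ be a non-elementary hyperbolic group and let $F\subseteq H$ be a finite subset. Then there are epimorphisms $H\to H_1\to H_2\to\cdots$ onto hyperbolic groups such that $F$ injects into $H_\infty=\colim_i H_i$ and $\asmb_0^{H_\infty}$ is not rationally surjective.
\end{theorem}

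In particular there are such counterexamples with property (T).

\subsection{Comparison maps}
Two comparison maps were singled out in \cite[Section~0.6]{BEL} as places where the conjecture might break down. Both fail to be surjective for our group. In the second one, the structure maps of the system $K_0(C^*_r(G_i))$ are obtained from those of $K_0^{G_i}(\underline{E}G_i)$ through the isomorphisms $\asmb_0^{G_i}$.

\begin{corollary}
For the groups of Theorem~\ref{main}, neither of the maps
\[
K_0(l^1(G))\to K_0(C^*_r(G)),\qquad \colim_i K_0(C^*_r(G_i))\to K_0(C^*_r(G))
\]
is rationally surjective.
\end{corollary}

\begin{proof}
The second map factors through $\asmb^G_0$ by its definition. So does the first, since $G$ satisfies the Bost Conjecture \cite[Section~0.5]{BEL}. Apply Theorem~\ref{main}~(iii).
\end{proof}

\subsection{Discussion of known counterexamples}
The first counterexamples with trivial coefficients are due to OpenAI \cite{OAirr,OAinj,OAkk}, and Yu \cite{Yu} realized all numbers in $(0,1)$ as traces of projections. The use of \eqref{rational} together with a spectral gap had been proposed by Li, Nowak and Pooya \cite{LNP}.

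The groups of \cite{OAirr,Yu} are extensions of small cancellation groups by infinite vector spaces over finite fields. The vector space serves to switch off edges of the Cayley graph, so that isolated expanders appear. Yu writes his groups as colimits of groups of finite asymptotic dimension. The group of \cite{OAinj} contains $\IZ^2$, so it does not embed into any colimit of hyperbolic groups. To our knowledge no earlier counterexample has been shown to be such a colimit.

We use ideas from both \cite{OAirr} and \cite{OAinj}. From \cite{OAirr} we take the plan of counting finite relator graphs by a spectral projection, and of ordering them by their distance from a base point. From \cite{OAinj} we take the insight that a labelled graph can have unique long words although its spectral radius dominates that of the ambient tree. That paper also recovers a vertex digit by digit from a word, and deletes a small set of vertices to make the recovery work across graphs of different sizes.

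The new ingredient is a family of relator graphs coming from $SL_2(\IF[t])$. Their congruence coverings have arbitrarily large girth, uniform expansion and finite deck groups. This is what makes the approximating groups hyperbolic, and no extension by a vector space is needed.

\subsection{Strategy}
The group $\Phi$ is the fundamental group of a complete bipartite graph $K$ whose two kinds of vertices have degrees about $q^2$ and $q$. The operator counting reduced paths of length two has norm of order $q^{3/2}$ on the universal covering of $K$. Our relator graphs are almost $q$-regular, so on each of them this operator has one eigenvalue close to $q^2$.

We show that after imposing the relations, every translate of a relator graph contributes exactly one dimension to the spectrum near $q^2$, and that the rest of the spectrum is $O(q^{3/2})$. The translates of the $j$-th graph have finite stabilizers $S_j$. The resulting trace is $\sum_j|S_j|^{-1}$.

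\subsection{Open cases}
Our groups contain finite subgroups of unbounded order, and we do not settle the case of Gromov's original torsionfree groups. The method cannot do so. It produces a spectral gap which is uniform in the groups $G_i$, and for torsionfree hyperbolic $G_i$ the corresponding traces are integers. We make no claim about the injectivity of \eqref{asmb} or about the reformulated conjecture of \cite{BGW}.

\section{Graphical presentations}\label{sec:graphical}

Let $K$ be a finite connected graph. Let $c_j\colon\Theta_j\to K$, $j\in J$, be immersions of finite connected graphs, each containing a cycle. Denote by $S_j$ the group of automorphisms $s$ of $\Theta_j$ with $c_j\circ s=c_j$. It acts freely on $\Theta_j$.

The \emph{associated group} $G$ is the quotient of $\pi_1(K)$ by the normal subgroup generated by the images of all closed paths in the graphs $\Theta_j$. Let $\calc\to K$ be the covering with deck group $G$. Each $c_j$ lifts to $\calc$, and $G$ permutes the lifts simply transitively. A \emph{leaf of type $j$} is a lift of $c_j$, taken up to precomposition with $S_j$. Thus the leaves of type $j$ form one $G$-orbit, with stabilizer isomorphic to $S_j$.

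\begin{definition}[Small cancellation family]\label{sc}
We call $\{c_j\}$ a \emph{small cancellation family} with constants $\ell_j\ge1$ if the following holds:
\begin{enumerate}[(i)]
\item Let $\alpha$ and $\beta$ be reduced paths in $\Theta_i$ and $\Theta_j$ with the same image in $K$ and with more than $\ell_i$ edges. Then $i=j$ and $\beta=s(\alpha)$ for some $s\in S_i$;
\item The girth of $\Theta_j$ is at least $100\,\ell_j$.
\end{enumerate}
\end{definition}

This implies the graphical conditions $Gr'(1/6)$ and $Gr(7)$ of \cite{Gruber}. Attaching a cone to each leaf turns $\calc$ into a simply connected $C(6)$ graphical complex in the sense of \cite{OP}. We need the following known results.

\begin{theorem}[Graphical small cancellation]\label{known}
Consider a small cancellation family. Then:
\begin{enumerate}[(i)]
\item If $J$ is finite, $G$ is hyperbolic;
\item Every non-trivial reduced closed path in $\calc$ contains more than half of a lifted embedded cycle of some $\Theta_j$;
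\item Leaves are embedded. Two distinct leaves intersect in a tree or not at all. Three pairwise intersecting leaves have a common vertex;
\item Suppose that $J$ is finite and that every edge of $\calc$ lies in a leaf. Join two leaves by an edge if they intersect, and let $d$ be the distance from a fixed leaf in the resulting graph. Any two leaves which meet a leaf $Y$ and have distance $d(Y)-1$ meet each other. Any two intersecting leaves of the same distance $k\ge1$ meet a common leaf of distance $k-1$.
\end{enumerate}
\end{theorem}

Assertions (i) and (ii) are the hyperbolicity theorem and Greendlinger's lemma for graphical presentations \cite{Gruber,Ollivier}. There $K$ is a wedge of circles. One reduces to that case by identifying the vertices of $K$, which adds a free factor to $G$. Assertion (iii) is \cite[Lemma~6.10]{OP}. The nerve of the covering by the coned-off leaves is systolic \cite[Section~7]{OP}, and (iv) is the projection lemma for systolic complexes \cite[Section~7]{JS}.

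Dehn's algorithm, applied with assertion (ii), gives the next lemma.

\begin{lemma}\label{dehn}
Let $J_0\subseteq J$ and suppose that $\Theta_j$ has girth at least $2N$ for all $j\notin J_0$. If a loop in $K$ of length at most $N$ is trivial in $G$, it is trivial in the group associated to $\{c_j\mid j\in J_0\}$.\qed
\end{lemma}

For the rest of this section assume the hypotheses of Theorem~\ref{known}~(iv). Each leaf meets only finitely many others. We can therefore enumerate the leaves in such a way that $d$ is non-decreasing. The \emph{gate} of a leaf $Y$ is its intersection with the union of all earlier leaves. The \emph{block} $Y^\circ$ is the set of vertices of $Y$ outside the gate. The blocks partition the vertices of $\calc$. This partition is not $G$-invariant.

\begin{lemma}[Gates]\label{gate}
Let $Y$ be a leaf of type $j$ other than the first leaf. Then its gate is connected and lies in a ball of radius $3\ell_j$ in $Y$. The concentric ball of radius $3\ell_j+2$ spans a tree.
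\end{lemma}

\begin{proof}
The intersection of $Y$ with another leaf has diameter at most $\ell_j$, by Definition~\ref{sc}~(i) and Theorem~\ref{known}~(iii). An earlier leaf meeting $Y$ has distance $d(Y)-1$ or $d(Y)$, and all leaves of distance $d(Y)-1$ are earlier than $Y$. Fix one of the latter, $X_0$, which meets $Y$.

If $X$ meets $Y$ and $d(X)=d(Y)-1$, then $X$ meets $X_0$. Hence $Y\cap X$ meets $Y\cap X_0$, by Theorem~\ref{known}~(iii). If $X\neq Y$ meets $Y$ and $d(X)=d(Y)$, there is a leaf $X'$ of distance $d(Y)-1$ which meets both. Hence $Y\cap X$ meets $Y\cap X'$.

So every vertex of the gate can be reached from a fixed vertex of $Y\cap X_0$ through at most three intersections, all contained in the gate. The last assertion follows from the bound on the girth.
\end{proof}

Call an edge of $\calc$ \emph{inner} if it is an edge of some leaf $Y$ with both ends in $Y^\circ$, and \emph{outer} otherwise.

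Let $e$ be an outer edge and let $Y$ be the first leaf containing it. Then $e$ is not an edge of the gate of $Y$. By Lemma~\ref{gate} it cannot have both ends in the gate. So one end, the \emph{child}, lies in $Y^\circ$, and the other end, the \emph{parent}, lies in the gate. By the same lemma a vertex of $Y^\circ$ has at most one neighbour in $Y$ belonging to the gate, and the edges of $Y$ at such a vertex lie in the tree described there. This proves:

\begin{lemma}\label{children}
Every vertex is the child of at most one outer edge. The inner edges which have a child as an end form a forest.\qed
\end{lemma}

\section{The relator graphs}\label{sec:relators}

Fix a prime $q\ge10^6$ and put $\varepsilon=q^{-1/2}$.

\subsection{Congruence graphs}
Let $\Gamma\subseteq SL_2(\IF[t])$ be generated by the two subgroups
\[
U_1=\left\{\begin{pmatrix}1&a\\0&1\end{pmatrix}\;\middle|\;a\in\IF\right\},\qquad
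U_2=\left\{\begin{pmatrix}1&0\\at&1\end{pmatrix}\;\middle|\;a\in\IF\right\}.
\]
For $N\ge2$ let $Q_N$ be its image in $SL_2(\IF[t]/t^N)$. All elements of $\Gamma$ are upper unitriangular modulo $t$, so $Q_N$ is a $q$-group.

Define a bipartite graph $Z_N$ as follows. Its \emph{$A$-vertices} are the cosets $U_1\gamma$, its \emph{$B$-vertices} are the cosets $U_2\gamma$, and each $\gamma\in Q_N$ is an edge from $U_1\gamma$ to $U_2\gamma$. This graph is connected and $q$-regular, with $|Q_N|/q$ vertices on each side. The group $Q_N$ acts on it from the right.

We use the following consequence of Drinfeld's theorem \cite{Drinfeld}; see \cite{Morgenstern}. Let $\Delta(N)\subseteq SL_2(\IF[t])$ be the principal congruence subgroup of level $t^N$. Consider the $\Delta(N)$-invariant functions on the vertices of the Bruhat-Tits tree of $\IF((t^{-1}))$. Give them the $L^2$-norm in which each orbit is weighted by the inverse order of its stabilizer. Then the spectrum of the adjacency operator consists of the simple eigenvalues $\pm(q+1)$ and a subset of $[-2\sqrt q,2\sqrt q]$.

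\begin{lemma}\label{ramanujan}
The graph $Z_N$ has girth at least $2N$. Its adjacency operator has only one eigenvalue greater than $2\sqrt q$, counted with multiplicity.
\end{lemma}

\begin{proof}
A cycle of length $2k$ gives a product of $k$ matrices of the form
\[
\begin{pmatrix}1&0\\bt&1\end{pmatrix}\begin{pmatrix}1&a\\0&1\end{pmatrix}=\begin{pmatrix}1&a\\bt&abt+1\end{pmatrix},\qquad a,b\neq0,
\]
which is trivial modulo $t^N$. The lower right entry of such a product has degree exactly $k$. Hence $k\ge N$.

Put $\calo=\IF[[t^{-1}]]$. Let $x_1$ and $x_2$ be the adjacent vertices of the tree given by the lattices $\calo\oplus\calo$ and $\calo\oplus t\calo$. The stabilizer of $x_1$ in $SL_2(\IF[t])$ is $SL_2(\IF)$. That of $x_2$ consists of the lower triangular matrices whose off-diagonal entry has degree at most one. Both meet $\Delta(N)$ trivially. Reduction modulo $t$ shows that they meet $\Delta(N)\Gamma$ in $U_1$ and $U_2$ respectively. Hence the $\Delta(N)$-orbits in
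\[
\Omega=\Delta(N)\Gamma x_1\cup\Delta(N)\Gamma x_2
\]
have weight one and correspond to $Q_N/U_1\amalg Q_N/U_2$.

The neighbours of $x_1$ are the vertices $gx_2$ with $g\in SL_2(\IF)$. If $gx_2\in\Omega$, reduction modulo $t$ shows that $g$ is the product of an element of $U_1$ and a lower triangular matrix. So the neighbours of $x_1$ in $\Omega$ are exactly the vertices of $U_1x_2$.

Therefore the compression of the adjacency operator to the functions supported on $\Omega$ is the adjacency operator of $Z_N$, after inverting the group elements. The min-max principle finishes the proof.
\end{proof}

\subsection{Labels}
Let $W$ be the space of finitely supported sequences $w=(w_1,w_2,\ldots)$ in $\IF$. Identify it with $(\IF[t,t^{-1}]/\IF[t])^2$ by
\[
w\mapsto\Bigl(\sum_{k\ge1}w_{2k-1}t^{-k},\ \sum_{k\ge1}w_{2k}t^{-k}\Bigr).
\]
Then $\Gamma$ acts linearly on $W$. The element with parameter $a$ acts by
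\begin{equation}\label{action}
w_k\mapsto w_k+aw_{k+1}\quad
\begin{cases}\text{for all odd }k,&\text{if it lies in }U_1;\\
\text{for all even }k,&\text{if it lies in }U_2,\end{cases}
\end{equation}
and it fixes the remaining entries. Let $W_n$ be the subspace of sequences with $w_k=0$ for $k>2n$. It is invariant, and the action on it factors through $Q_N$ for $N\ge n$.

For $j\ge1$ put
\[
n_j=j^2+1,\qquad \ell_j=4(n_j+j).
\]
Notice that $n_i+i\le n_j$ for $i<j$. Call $w\in W_{n_j}$ \emph{bad} if one of the following holds:
\begin{itemize}
\item[(a)] $w_2=0$;
\item[(b)] $w_3=0$;
\item[(c)] For some $i<j$ we have $w_{2k}=0$ for all $k$ with $n_i<k\le n_i+i$.
\end{itemize}
The proportion of bad elements is at most $2/q+\sum_{i\ge1}q^{-i}\le4/q$. So we can fix $y_j\in W_{n_j}$ such that at most this proportion of the orbit $\Gamma y_j$ is bad.

Now let $N_j\ge50\,\ell_j$ be an integer, to be chosen later, and put $m_j=|Q_{N_j}|/q$. The \emph{state} of an edge $\gamma$ of $Z_{N_j}$ is the sequence $\gamma y_j$. By \eqref{action}, the edges at an $A$-vertex have states with the same even entries. The edges at a $B$-vertex have states with the same odd entries. Delete from $Z_{N_j}$ the $A$-vertices satisfying (a) or (c) and the $B$-vertices satisfying (b). This removes exactly the edges whose state is bad.

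\begin{lemma}\label{giant}
The remaining graph has a unique component $\Theta_j$ of average degree greater than $2\sqrt q$. It has at least $(1-2\varepsilon-4\varepsilon^2)\,qm_j$ edges, and hence at least $(1-2\varepsilon-4\varepsilon^2)\,m_j$ vertices on each side.
\end{lemma}

\begin{proof}
The remaining graph is an induced subgraph of $Z_{N_j}$ with at least $(1-4/q)qm_j$ edges. By Lemma~\ref{ramanujan} and the min-max principle it has at most one eigenvalue greater than $2\sqrt q$. So at most one component has average degree greater than $2\sqrt q$. The other components contain together at most $\sqrt q\cdot2m_j=2\varepsilon qm_j$ edges.
\end{proof}

Let $K$ be the complete bipartite graph with $A$-vertices $\IF^\times$ and $B$-vertices $\IF\times\IF^\times$. Its $A$-vertices have degree less than $q^2$, and its $B$-vertices have degree less than $q$.

Define $c_j\colon\Theta_j\to K$ by sending an edge with state $w$ to the edge from $w_2$ to $(w_1,w_3)$. This is a map of graphs. Moreover, at an $A$-vertex the parameter $a$ in \eqref{action} can be read off from the change of $w_1$, since $w_2\ne0$. At a $B$-vertex it can be read off from the change of $w_2$, since $w_3\ne0$. In particular $c_j$ is an immersion.

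\subsection{The small cancellation condition}

\begin{lemma}[Labels determine states]\label{recover}
Consider reduced paths with edges $e_{-L},\ldots,e_L$ in $\Theta_i$ and $e'_{-L},\ldots,e'_L$ in $\Theta_j$ which have the same image in $K$. Then the states of $e_0$ and $e'_0$ agree in their first $L+3$ entries.
\end{lemma}

\begin{proof}
Let $z_k\in W$ be the difference of the states of $e_k$ and $e'_k$. Its first three entries vanish. Consecutive edges of a reduced path differ by non-trivial elements which lie alternately in $U_1$ and $U_2$. These elements are determined by the image in $K$, so they are the same for both paths. By linearity they also carry $z_k$ to $z_{k\pm1}$.

Suppose that $z_0\neq0$, and let $\nu\ge4$ be the position of its first non-zero entry. By \eqref{action}, a non-trivial element of $U_1$ moves an even leading position down by exactly one. A non-trivial element of $U_2$ does the same for an odd leading position greater than one.

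Leave $e_0$ through its $A$-vertex if $\nu$ is even and through its $B$-vertex if $\nu$ is odd. Then the leading position decreases by one at each of the next $L$ steps. It always remains at least $4$, so $\nu\ge L+4$.
\end{proof}

\begin{proposition}\label{family}
For all choices of $N_j\ge50\,\ell_j$, the maps $c_j$ form a small cancellation family with constants $\ell_j$. The group $S_j$ is the stabilizer of $y_j$ in $Q_{N_j}$. In particular $|S_j|$ is a power of $q$, and
\begin{equation}\label{index}
|Q_{N_j}|/|S_j|\le q^{2n_j}.
\end{equation}
\end{proposition}

\begin{proof}
The girth condition follows from Lemma~\ref{ramanujan}. The stabilizer of $y_j$ acts on $Z_{N_j}$ from the right and preserves states. It therefore preserves the unique component $\Theta_j$ and commutes with $c_j$.

Consider reduced paths in $\Theta_i$ and $\Theta_j$ with the same image and more than $\ell_i$ edges. Since the constants $\ell_i$ increase, we may assume $i\le j$. Lemma~\ref{recover}, applied with $L=2(n_i+i)$, gives corresponding edges $\gamma$ and $\gamma'$ whose states agree in the first $2(n_i+i)$ entries.

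If $i<j$, the state of $\gamma'$ satisfies (c), because the state of $\gamma$ lies in $W_{n_i}$. This is impossible for an edge of $\Theta_j$. Hence $i=j$ and $\gamma y_j=\gamma'y_j$. So $\gamma'=\gamma s$ for an element $s$ of the stabilizer. Since $c_j$ is an immersion, $s$ carries the first path to the second.

Finally, apply this to a long reduced path and its image under an element of $S_j$. As $S_j$ acts freely, that element lies in the stabilizer of $y_j$.
\end{proof}

The numbers $m_j$ and $|S_j|$ tend to infinity with $N_j$, by the girth bound and \eqref{index}. From now on we take $N_j$ so large that
\begin{equation}\label{large}
m_j\ge2\cdot4^j\cdot q^{3\ell_j+2n_j+2}.
\end{equation}

\section{A uniform spectral gap}\label{sec:gap}

Fix $i\ge1$, and let $K'\subseteq K$ be the union of the images of $\Theta_1,\ldots,\Theta_i$. By Lemma~\ref{giant} each $\Theta_j$ has a $B$-vertex of degree greater than $q/2$. So its image contains more than half of the $A$-vertices of $K$. Hence $K'$ is connected.

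Let $G'$ be the group associated to the maps $c_j\colon\Theta_j\to K'$ for $j\le i$, and let $\calc\to K'$ be the corresponding covering. Every edge of $\calc$ lies in a leaf, so all results of Section~\ref{sec:graphical} apply.

Let $\calc_A$ and $\calc_B$ be the two classes of vertices. Let $D\colon l^2(\calc_B)\to l^2(\calc_A)$ be the incidence operator, and let $\deg$ be multiplication by the degree on $l^2(\calc_A)$. Put
\begin{equation}\label{defT}
T=q^{-2}(DD^*-\deg).
\end{equation}
The matrix entries of $q^2T$ count reduced paths of length two.

The group $G'$ acts freely on $\calc_A$, with a finite number $r$ of orbits. So $T$ is given by a self-adjoint element of $M_r(\IQ G')$ acting in the regular representation. After choosing a maximal tree in $K'$, this element is the image of a self-adjoint matrix over $\IQ[\pi_1(K')]$ which depends only on $K'$.

\begin{proposition}[Uniform gap]\label{gap}
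The spectrum of $T$ in $M_r(C^*_r(G'))$ lies in $\Sigma$. The spectral projection $P$ belonging to the upper interval satisfies
\[
\tr(P)=\sum_{j=1}^i|S_j|^{-1}.
\]
\end{proposition}

Let $\call$ be the set of leaves. For $Y\in\call$ let $u_Y$ be the normalized characteristic function of $Y^\circ\cap\calc_A$. Since the blocks are disjoint,
\[
V\colon l^2(\call)\to l^2(\calc_A),\qquad\delta_Y\mapsto u_Y,
\]
is an isometry. It is not equivariant. We first compare $T$ with $VV^*$, and then compare $V$ with an equivariant map.

A gate in a leaf of type $j$ has at most $q^{3\ell_j+1}$ vertices. By \eqref{large} this is at most $\varepsilon^2m_j/8$. Together with Lemma~\ref{giant} this shows that a block of type $j$ contains at least $(1-3\varepsilon)m_j$ vertices on each side.

\begin{lemma}\label{approx}
We have $\|T-VV^*\|\le19\varepsilon$.
\end{lemma}

\begin{proof}
Write $D=D_0+D_1+D_2$. Here $D_0$ comes from the inner edges, $D_1$ from the outer edges whose child is an $A$-vertex, and $D_2$ from the outer edges whose child is a $B$-vertex.

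We begin with $D_0$. It is the direct sum of the incidence operators $D_Y$ of the blocks. A block of type $j$ is an induced subgraph of $Z_{N_j}$. By Lemma~\ref{ramanujan}, the incidence operator of $Z_{N_j}$ is within $2\sqrt q$ of $q\,e_Ae_B^*$, where $e_A$ and $e_B$ are the constant unit vectors on the two sides.

Compress this estimate to the block, and let $v_Y$ be the normalized characteristic function of $Y^\circ\cap\calc_B$. The compression of $e_Ae_B^*$ is $\theta\,u_Yv_Y^*$ for some $\theta\in[1-3\varepsilon,1]$. Hence
\[
\|q^{-1}D_Y-u_Yv_Y^*\|\le5\varepsilon.
\]
Since $\|D_Y\|\le q$, we conclude
\begin{equation}\label{inner}
\|D_0\|\le q,\qquad\|q^{-2}D_0D_0^*-VV^*\|\le10\varepsilon.
\end{equation}

Next we treat the outer edges. By Lemma~\ref{children} a child has only one parent. So $D_1^*D_1$ and $D_2D_2^*$ are diagonal, and their entries count the children of a vertex. The degree bounds for $K$ give
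\[
\|D_1\|\le\sqrt q,\qquad\|D_2\|\le q.
\]
The diagonal operator $\deg-D_2D_2^*$ counts the inner edges at an $A$-vertex and possibly one edge to its parent. So its norm is at most $q+1$.

Let $E$ be the projection onto the functions supported on those $B$-vertices which are children. Then $D_2=D_2E$. By Lemma~\ref{children}, $D_0E$ is the incidence operator of a forest whose degrees are at most $q$. Hence $\|D_0E\|\le2\sqrt q$, and
\[
\|D_0D_2^*\|=\|D_0ED_2^*\|\le2q^{3/2}.
\]

Now expand $DD^*$ in \eqref{defT}:
\begin{align*}
q^2T-D_0D_0^*={}&(D_0D_1^*+D_1D_0^*)+(D_0D_2^*+D_2D_0^*)+(D_1D_2^*+D_2D_1^*)\\
&+D_1D_1^*+(D_2D_2^*-\deg).
\end{align*}
The norm of the right hand side is at most
\[
2q^{3/2}+4q^{3/2}+2q^{3/2}+q+(q+1)\le9q^{3/2}.
\]
Dividing by $q^2$ and using \eqref{inner} proves the lemma.
\end{proof}

For a leaf $Y$ let $Y_A$ be the set of all its $A$-vertices, including those in the gate. Let $\xi_Y$ be the normalized characteristic function of $Y_A$.

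\begin{lemma}\label{equivariant}
The assignment $\delta_Y\mapsto\xi_Y$ defines a bounded $G'$-equivariant operator $\Xi\colon l^2(\call)\to l^2(\calc_A)$ with $\|\Xi-V\|\le2\varepsilon$.
\end{lemma}

\begin{proof}
Equivariance is clear. Write $\Xi=\Xi'+\sum_{j\le i}\Xi_j$. Here $\Xi'$ restricts each $\xi_Y$ to its block, and $\Xi_j$ restricts $\xi_Y$ to its gate for the leaves of type $j$ and vanishes on the other leaves.

For $Y$ of type $j$ we have $|Y_A|\ge m_j/2$. So the gate contains at most the proportion $\varepsilon^2$ of $Y_A$. Therefore $\Xi'\delta_Y$ is a multiple of $u_Y$ by a number in $[1-\varepsilon^2,1]$, and $\|\Xi'-V\|\le\varepsilon$.

A lift of $c_j$ whose image contains a given $x\in\calc_A$ is determined by the $A$-vertex of $\Theta_j$ which it sends to $x$. Each leaf corresponds to $|S_j|$ lifts. By \eqref{index}, $x$ lies in at most $m_j/|S_j|\le q^{2n_j}$ leaves of type $j$.

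Thus the matrix of $\Xi_j$ has at most $q^{2n_j}$ non-zero entries in each row and at most $q^{3\ell_j+1}$ in each column. Its entries are at most $(2/m_j)^{1/2}$. The Schur test and \eqref{large} give
\[
\|\Xi_j\|^2\le\frac{2\,q^{2n_j+3\ell_j+1}}{m_j}\le4^{-j}\varepsilon^2.
\]
Hence $\sum_j\|\Xi_j\|\le\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gap}]
The operator $VV^*$ is a projection and $19\varepsilon<1/50$. So Lemma~\ref{approx} shows that the spectrum of $T$ lies in $\Sigma$. Hence $P$ belongs to $M_r(C^*_r(G'))$, and
\[
\|P-VV^*\|\le\|P-T\|+\|T-VV^*\|\le38\varepsilon.
\]

The operator $\Psi=P\Xi$ is equivariant. By Lemma~\ref{equivariant},
\[
\|\Psi-V\|\le\|\Xi-V\|+\|PV-V\|\le40\varepsilon\le0.04.
\]
It follows that $\|\Psi^*\Psi-1\|<1$ and $\|\Psi\Psi^*-P\|<1$. So $\Psi$ is a bounded equivariant isomorphism from $l^2(\call)$ onto the image of $P$. These two spaces therefore have the same von Neumann dimension.

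As a $G'$-set, $\call$ is the disjoint union of the orbits $G'/S_j$ for $j\le i$. The von Neumann dimension of $l^2(G'/S_j)$ is $|S_j|^{-1}$, and that of the image of $P$ is $\tr(P)$.
\end{proof}

\section{Passage to the colimit}\label{sec:limit}

The next lemma needs no homomorphisms between the reduced group $C^*$-algebras.

\begin{lemma}\label{limit}
Let $\Phi\to G_1\to G_2\to\cdots$ be epimorphisms with colimit $G$, and let $T\in M_r(\IQ\Phi)$ be self-adjoint. Suppose that for all large $i$ the spectrum of $T$ over $C^*_r(G_i)$ lies in $\Sigma$. Then so does its spectrum over $C^*_r(G)$. The traces of the spectral projections $P_i$ and $P$ belonging to the upper interval satisfy $\tr(P)=\lim_i\tr(P_i)$.
\end{lemma}

\begin{proof}
Let $\mu_i$ and $\mu$ be the spectral measures of $T$ with respect to the traces of $G_i$ and $G$. An element of $\Phi$ is trivial in $G$ if and only if it is trivial in $G_i$ for all large $i$. So each moment of $\mu_i$ is eventually equal to the corresponding moment of $\mu$. All these measures are supported in one bounded interval, hence $\mu_i\to\mu$ weakly.

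Therefore $\mu$ is supported in $\Sigma$. Since the trace is faithful, the support of $\mu$ is the spectrum of $T$ over $C^*_r(G)$. Finally, the characteristic function of the upper interval is continuous on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\Phi=\pi_1(K)$ and fix a finite generating set. Let $G_i$ be the group associated to the maps $c_j\colon\Theta_j\to K$ for $j\le i$. The colimit $G$ is the group associated to the whole family. By Proposition~\ref{family} and Theorem~\ref{known}~(i), each $G_i$ is hyperbolic. Let $\delta_i$ be a hyperbolicity constant of its Cayley graph.

Choose $N_1<N_2<\cdots$ inductively, subject to $N_j\ge50\,\ell_j$ and \eqref{large}. For $j\ge2$ take $N_j$ so large that in addition:
\begin{itemize}
\item $|S_j|\ge q\,|S_{j-1}|^j$;
\item Every element of $\Phi$ of word length at most $2j(\delta_{j-1}+1)$ is represented by a loop in $K$ of length at most $N_j$.
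\end{itemize}

(i) By Lemma~\ref{dehn}, the map $G_{j-1}\to G$ is injective on the ball of radius $j(\delta_{j-1}+1)$. So the ratio of the hyperbolicity constant to the injectivity radius tends to zero. This means that $G$ is lacunary hyperbolic \cite[Theorem~1.1]{OOS}.

(ii) The union of the images of $\Theta_1,\ldots,\Theta_i$ in $K$ is independent of $i$ for large $i$. Call it $K'$. Then $\pi_1(K')$ is a free factor of $\Phi$, and \eqref{defT} defines one matrix $T\in M_r(\IQ\Phi)$.

For large $i$, the group $G'$ of Section~\ref{sec:gap} is a free factor of $G_i$, because all relators lie in $K'$. Inclusions of groups induce trace preserving embeddings of reduced $C^*$-algebras. So Proposition~\ref{gap} and Lemma~\ref{limit} show that the spectrum of $T$ over $C^*_r(G)$ lies in $\Sigma$ and that
\[
\tr(P)=\sum_{j=1}^\infty|S_j|^{-1}.
\]
Write $|S_j|=q^{k_j}$. Then $k_j\ge jk_{j-1}+1$. The expansion of $\tr(P)$ in base $q$ thus has infinitely many digits $1$, separated by arbitrarily long runs of zeros. Hence $\tr(P)$ is irrational.

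(iii) This follows from (ii) and \eqref{rational}.
\end{proof}

\section{Quotients of arbitrary hyperbolic groups}

We use Osin's Dehn filling theorem \cite[Theorem~1.1]{Osin07}. Let $H$ be hyperbolic relative to a subgroup $L$, and let $F\subseteq H$ be finite. Then there is a finite set $F_0\subseteq L\setminus\{1\}$ such that for every normal subgroup $R$ of $L$ disjoint from $F_0$ the following holds. The group $L/R$ embeds into $H/\langle\!\langle R\rangle\!\rangle$, this quotient is hyperbolic relative to $L/R$, and $F$ injects into it.

\begin{proof}[Proof of Theorem~\ref{quotients}]
The free group $\Phi=\pi_1(K)$ depends only on $q$. By \cite[Theorem~6.14]{DGO}, $H$ contains a hyperbolically embedded subgroup $L\cong\Phi\times E$, where $E$ is the maximal finite normal subgroup of $H$. It is almost malnormal \cite[Proposition~4.33]{DGO} and quasiconvex \cite{Sisto}. Hence $H$ is hyperbolic relative to $L$ \cite[Theorem~7.11]{Bowditch}. Let $F_0$ be as above.

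Carry out the construction of Section~\ref{sec:limit} with $N_1$ so large that every element of $F_0\cap\Phi$ is represented by a loop of length at most $N_1$. Let $R_i$ and $R$ be the kernels of $\Phi\to G_i$ and $\Phi\to G$. They are normal in $L$. By Lemma~\ref{dehn} with $J_0=\emptyset$, they are disjoint from $F_0$.

Put $H_i=H/\langle\!\langle R_i\rangle\!\rangle$. This group is hyperbolic relative to the hyperbolic group $G_i\times E$, and hence is hyperbolic \cite[Corollary~2.41]{Osin06}. The colimit $H_\infty=H/\langle\!\langle R\rangle\!\rangle$ contains $G$, and $F$ injects into it.

The image of $P$ in $M_r(C^*_r(H_\infty))$ has the same irrational trace as $P$. By \eqref{rational}, no non-zero multiple of its class lies in the image of $\asmb_0^{H_\infty}$.
\end{proof}

\end{document}
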